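\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{problem}{Problem}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\N{\mathcal N}
\def\Q{\mathcal Q}
\def\E{\mathsf E}
\def\Sc{\mathcal S}
\def\LL{\mathcal L}
\def\lc{\lesssim}
\def\eps{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title[Bochner--Riesz means on Lie group algebras]{Endpoint estimates for Bochner--Riesz means on Lie group von Neumann algebras and Schatten classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Bochner--Riesz means of order $\frac{d-1}2$ are of weak type $(1,1)$ on the von Neumann algebra of every unimodular Lie group of dimension $d\ge2$. For curved boundaries we prove weak type $(p,p)$ at the critical index for $1<p\le\frac{2(d+1)}{d+3}$, and show that the index is sharp. The same results hold for Schur multipliers without translation invariance, including the spherical ones.
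\end{abstract}

\maketitle

\section{Introduction and main results}

Summing Fourier series over a nonabelian group leads to two kinds of operators: Fourier multipliers on the $L_p$ spaces of the group von Neumann algebra, and Schur multipliers on the Schatten classes $\Sc_p$ (see \cite{LS11,NR11,PRS22,CGPT23} and the survey \cite{Par25}). This paper concerns multipliers of both kinds whose symbols are singular along a hypersurface.

The classical model is the Bochner--Riesz symbol $(1-|\xi|^2)_+^\delta$ on $\R^d$, $d\ge2$. Put
\[
\delta_p=d\Big|\frac1p-\frac12\Big|-\frac12,\qquad p_d=\frac{2(d+1)}{d+3}.
\]
In the Stein--Tomas range $1\le p\le p_d$, this symbol is an $L_p$ multiplier exactly when $\delta>\delta_p$ \cite{Fef73,Tom75}. At $\delta=\delta_p$ it is of weak type $(p,p)$, by M.~Christ \cite{Chr88,Chr87} for $p<p_d$ and by T.~Tao \cite{Tao96} for $p=p_d$. The scalar strong type problem for the remaining exponents is covered by the local smoothing theorem announced in \cite{OAI26}.

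J.~Parcet, M.~de la Salle and E.~Tablate \cite{PST25} extended Fefferman's ball multiplier theorem to Schur multipliers and to Lie groups: a jump across a curved hypersurface gives an unbounded multiplier whenever $p\ne2$. The next question is the following.

\begin{problem}
Let $\phi$ define a curved hypersurface in a product of two $d$-dimensional manifolds. For which $\delta>0$ is $\phi_+^\delta$ locally a Schur multiplier of $\Sc_p$, and what happens at the critical value of $\delta$? What is the answer for Fourier multipliers on the von Neumann algebra of a Lie group?
\end{problem}

On the sphere, this is a model case of the question in \cite[Section 1.3]{Par25} of how regular $F$ must be for $F(\langle x,y\rangle)$ to be an $\Sc_p$ multiplier. Necessary conditions of this type underlie the failure of approximation properties in higher rank \cite{LS11,dLS18,Sal26}.

For translation invariant symbols, Z.~Chen, Q.~Xu and Z.~Yin \cite{CXY13} began the study on quantum tori. X.~Lai obtained the sharp $L_p$ bounds there for $d=2$ \cite{Lai22}, and the critical weak type $(1,1)$ bound for all $d$ \cite{Lai26}. Another proof of the latter is given in \cite{HWWX26}, where it is also transferred to amenable groups through finite-dimensional cocycles. Without translation invariance, symbols singular on the diagonal are treated in \cite{CGPT23} and, for $p=1$, by Y.~Tian \cite{Tia26}. Spherical symbols on $\mathbb S^2$ are studied for $4/3\le p\le4$ in \cite{L26}.

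We solve the Problem, endpoint included, in the whole Stein--Tomas range. We do not obtain sharp bounds for $|\frac1p-\frac12|<\frac1{d+1}$, and in particular we do not reach the exponents near $2$ considered in \cite{Sal26}.

Let $M$ be a $d$-dimensional manifold and let $\phi\in C^\infty(M\times M)$ be real. We call $\phi$ \emph{transversal} at a point if $\nabla_x\phi\neq0$ and $\nabla_y\phi\ne0$ there. We call it \emph{curved} if the form $\partial^2_{xy}\phi$ is in addition nondegenerate on $\ker d_x\phi\times\ker d_y\phi$. Equivalently, the rotational curvature does not vanish:
\begin{equation}\label{e:curv}
\det\begin{pmatrix}0&\nabla_y\phi\\ \nabla_x\phi&\partial^2_{xy}\phi\end{pmatrix}\ne0 .
\end{equation}
The term \emph{$p$-admissible} will mean transversal if $p=1$, and curved if $p>1$.

Let $(\N,\tau)$ be a semifinite von Neumann algebra and $P$ a spectral measure on $M$ with values in $\N$. The Schur multiplier with symbol $m$ is
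\[
S_m(A)=\iint m(x,y)\,dP(x)\,A\,dP(y).
\]
If $\N=B(L_2(M))$ and $P$ acts by multiplication, $S_m$ multiplies the kernel of $A$ by $m$. The general form allows discrete index sets and operator coefficients.

\begin{theorem}\label{t:schur}
Let $1\le p\le p_d$, $\delta\ge\delta_p$ and $a\in C_c^\infty(M\times M)$. Suppose that $\phi$ is $p$-admissible on $\supp a\cap\{\phi=0\}$, and let $m=a\phi_+^\delta$. Then for all $A\in L_p(\N)$ and $\lambda>0$,
\[
\lambda^p\,\tau\big(\chi_{(\lambda,\infty)}(|S_m(A)|)\big)\lc\|A\|_p^p ,
\]
with a constant independent of $(\N,\tau,P)$.
\end{theorem}

The proof also handles general functions of $\phi$ with critical Sobolev regularity. See \cite{LRS14} for results of this kind on scalar radial multipliers.

\begin{theorem}\label{t:sob}
Let $1\le p\le p_d$ and $a\in C_c^\infty(M\times M)$, and suppose that $\phi$ is $p$-admissible on $\supp a$. If $F\in W^{\alpha,2}(\R)$ with $\alpha=d(\frac1p-\frac12)$, then the conclusion of Theorem \ref{t:schur} holds for $m=aF(\phi)$.
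\end{theorem}

On $\mathbb S^d$, the function $\langle x,y\rangle$ is curved wherever $x\ne\pm y$. Indeed, both kernels equal $\{x,y\}^\perp$ and the form is the inner product. So the theorems apply to $(\langle x,y\rangle-t)_+^\delta$ for $|t|<1$, and to $F(\langle x,y\rangle)$ for $F$ supported in $(-1,1)$.

Next let $G$ be a Lie group of dimension $d$ with identity $e$. Let $\rho\in C^\infty(G)$ be real, with $\{\rho\ge0\}$ compact and $d\rho\neq0$ on $\{\rho=0\}$. Then $\phi(x,y)=\rho(xy^{-1})$ is transversal on its zero set, and we call $\rho$ curved if $\phi$ is curved there. Small balls in exponential coordinates are curved in every $G$. Indeed, for $\rho(\exp Z)=1-|Z|^2/r^2$, the matrix $r^2\partial^2_{xy}\phi$ equals $2I$ at $(e,e)$, so it is definite nearby, and the two kernels differ by $O(r)$.

Let $H\subset G$ be a closed unimodular subgroup. If $H$ is discrete, let $\sigma$ be any normalized $2$-cocycle on $H$; otherwise let $\sigma=1$. Let $\LL_\sigma H$ be the von Neumann algebra of the $\sigma$-regular representation $(u_g)$, with its Plancherel trace. We omit $\sigma$ when it is trivial. Put
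\[
T_mf=\int_H m(g)\widehat f(g)\,u_g\,dg .
\]

\begin{theorem}\label{t:group}
Let $1\le p\le p_d$ and $\delta\ge\delta_p$, and assume that $\rho$ is curved if $p>1$. Then $T_{\rho_+^\delta}$ is of weak type $(p,p)$ on $\LL_\sigma H$, with a constant independent of $H$ and $\sigma$. In particular this holds on $\LL G$ when $G$ is unimodular.
\end{theorem}

No amenability is assumed, so $G=\mathrm{SL}_n(\R)$ is included. The uniformity in $H$ gives a convergence theorem for Fourier series.

\begin{corollary}\label{c:nil}
In Theorem \ref{t:group}, let $G$ be a simply connected nilpotent group with automorphic dilations $(D_t)_{t>0}$, and let $\rho(e)=1$. For a discrete subgroup $\Gamma$ and $f\in L_p(\LL_\sigma\Gamma)$, the means
\[
\mathrm B_R^\delta f=\sum_{\gamma\in\Gamma}\rho(D_{1/R}\gamma)_+^\delta\,\widehat f(\gamma)\,u_\gamma
\]
satisfy $\sup_R\|\mathrm B^\delta_Rf\|_{p,\infty}\lc\|f\|_p$. They converge to $f$ in $L_{p,\infty}$, hence in measure, as $R\to\infty$.
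\end{corollary}

For $\Gamma=\Z^d$, $\rho(\xi)=1-|\xi|^2$ and $p=1$, this is the theorem of \cite{Lai26}. Our last result shows that the index is exact.

\begin{theorem}\label{t:sharp}
Let $1<p<\infty$, $|\frac1p-\frac12|\ge\frac1{d+1}$ and $\delta>0$. Each of the following statements holds if and only if $\delta>\delta_p$.
\begin{enumerate}[\rm (i).]
\item $S_{a\phi_+^\delta}$ is bounded on $\Sc_p(L_2(M))$. Here $\phi$ is curved on $\supp a\cap\{\phi=0\}$, and $a$ does not vanish identically on $\{\phi=0\}$.
\item $T_{\rho_+^\delta}$ is bounded on $L_p(\LL G)$. Here $G$ is unimodular, $\rho$ is curved and $\{\rho=0\}\ne\emptyset$.
\item $\mathrm B^\delta_R$ is bounded on $L_p(\LL\Gamma)$ uniformly in $R\ge1$. Here $\rho$ is curved and $\Gamma$ is a lattice, in the setting of Corollary \ref{c:nil}.
\end{enumerate}
\end{theorem}

By interpolation, the weak type estimates fail in these three situations for $0<\delta<\delta_p$, also when $p=1$. The index depends on the topological dimension of $G$ and not on its volume growth. For the discrete Heisenberg group, which has growth of degree $4$, the critical order on $L_1$ is $1$.

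The symbols above do not in general come from a scalar convolution kernel, so the Calder\'on--Zygmund theory of operator-valued functions does not apply directly. We work on the frequency side. We stop $A^p$ along the block diagonal expectations of a dyadic grid, and at each stopping scale we approximate the symbol by piecewise polynomials. Cuculescu projections for block decompositions were combined with polynomial approximation in \cite{Tia26}. The polynomial part has small rank. The error is controlled by an $L_2$ estimate on the shells $|\phi-r|\le2^{-k}$, which is the main step of the paper.

For $p>1$ we prove the shell estimate by a $TT^*$ argument in the manner of \cite{Tom75,Chr87}. As in \cite[Section 6]{Lai26}, an off-diagonal corner is estimated in $L_\infty$ by the geometric mean of two diagonal corners, and is then paired with $L_1$. Lemma \ref{l:corner} is a variable coefficient form of that estimate. To reach $p=p_d$ we first treat a single spectral band of $A$ and then deduce decay between different bands, as is done for scalar functions in \cite{KT98,BS11}.

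\subsection*{Outline of the paper} Section \ref{s:pre} collects the background. Section \ref{s:trans} reduces the positive results to a statement on the unit cube. That statement is proved in Section \ref{s:cz}, apart from the shell estimate, which occupies Section \ref{s:shell}. Theorem \ref{t:sharp} is proved in Section \ref{s:sharp}.

\subsection*{Notation} Manifolds and groups are second countable, and $d\ge2$. Implicit constants in $\lc$ may depend on $d,p,\delta$ and the fixed data $a,\phi,F,G,\rho$. They never depend on the algebra or on the dyadic scales. We write $\tau(|A|>\lambda)$ for $\tau(\chi_{(\lambda,\infty)}(|A|))$, and $\langle t\rangle=1+|t|$. On $\R$ we use $\widehat\psi(t)=\int\psi(u)e^{-itu}du$. Finally, $Q=[0,1)^d$, and $\Q_k$ is the partition of $Q$ into dyadic cubes of side $2^{-k}$.

\section{Preliminaries on Schur multipliers}\label{s:pre}

\subsection{Noncommutative $L_p$ spaces}
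We refer to \cite{FK86,PX03} for the following facts. Let $\rk A$ be the trace of the support projection of $A$. The rank is subadditive, it satisfies $\rk(CAD)\le\rk A$, and
\begin{equation}\label{e:rank}
\tau(|A+B|>1)\le\rk A+\|B\|_2^2 .
\end{equation}
The bounded elements of finite rank are dense in $L_p(\N)$ for $p<\infty$, and it suffices to prove weak type estimates on them. The inner product of $L_2(\N)$ is $\langle B,B'\rangle=\tau(B'^*B)$. By real interpolation, a linear map which is bounded on $L_2$ and of weak type $(p,p)$ is bounded on $L_{p_1}$ for $p<p_1<2$.

\subsection{Schur multipliers on $L_2$}
Write $P_I=P(I)$. Left and right multiplication by $P$ are commuting spectral measures on $L_2(\N)$, and $S_m$ is the integral of $m$ against their product. Thus $m\mapsto S_m$ is a $*$-representation of the bounded Borel functions on $M\times M$, and $S_{\chi_{I\times J}}(B)=P_IBP_J$. Each $B\in L_2(\N)$ defines a finite measure $\nu_B$ on $M\times M$ such that
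\[
\nu_B(\Omega)=\|S_{\chi_\Omega}B\|_2^2,\qquad\langle S_mB,B\rangle=\int m\,d\nu_B .
\]
The measure $\nu_{B^*}$ is the image of $\nu_B$ under $(x,y)\mapsto(y,x)$. Computing the norm of the row operator $(S_{f_k})_k$ gives
\begin{equation}\label{e:cs}
\Big\|\sum_kS_{f_kg_k}B_k\Big\|_2^2\le\sup\Big(\sum_k|f_k|^2\Big)\sum_k\int|g_k|^2\,d\nu_{B_k}.
\end{equation}

\subsection{Block diagonal expectations}
Suppose that $P$ is a spectral measure on $Q$. Write $u(X)=\int u\,dP$, and set
\[
\E_k(B)=\sum_{I\in\Q_k}P_IBP_I,\qquad k\ge0 .
\]
This is the trace preserving conditional expectation onto the algebra $\N_k$ of elements which commute with all $P_I$, $I\in\Q_k$. These algebras decrease, and $\N_0=\N$. If $I$ is the disjoint union of sets $I_1,\dots,I_n$ and $g\ge0$, then $P_IgP_I\le n\sum_iP_{I_i}gP_{I_i}$ by the Cauchy--Schwarz inequality. Hence
\begin{equation}\label{e:reg}
\E_l(g)\le2^{d(k-l)}\E_k(g)\qquad(g\ge0,\ l\le k).
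\end{equation}

\section{Localization and transference}\label{s:trans}

All the positive results will follow from the next theorem.

\begin{theorem}\label{t:model}
Let $1\le p\le p_d$ and let $P$ be a spectral measure on $Q$. Let $a$ and $\phi$ be smooth near $\overline Q\times\overline Q$, and suppose that $\phi$ is $p$-admissible at every point of $\overline Q\times\overline Q$. Let $m=a\phi_+^\delta$ with $\delta\ge\delta_p$, or $m=aF(\phi)$ with $F\in W^{\delta_p+1/2,2}(\R)$. Then $S_m$ is of weak type $(p,p)$, with a constant independent of $(\N,\tau,P)$.
\end{theorem}

\begin{proof}[Proof of Theorems \ref{t:schur} and \ref{t:sob}]
After a finite partition of unity, $a$ is supported in the interior of a product $Q_1\times Q_2$ of coordinate cubes. We can arrange that either $\phi$ is $p$-admissible on the closure of this product, or, in Theorem \ref{t:schur}, $\phi$ has no zero there. In the second case $m$ is smooth. By Fourier inversion it is an absolutely convergent integral of symbols $\chi_{Q_1}(x)e^{i\xi\cdot x}\chi_{Q_2}(y)e^{i\eta\cdot y}$, so $S_m$ is bounded on $L_p$.

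In the first case, identify $Q_i$ with $Q$, and let $P^i$ be the restriction of $P$ to $Q_i$. Then $\widetilde P=P^1\oplus P^2$ is a spectral measure on $Q$ in the algebra $\widetilde P_QM_2(\N)\widetilde P_Q$. Its Schur multiplier with symbol $m$ sends
\[
\begin{pmatrix}0&P_{Q_1}AP_{Q_2}\\0&0\end{pmatrix}\quad\text{to}\quad\begin{pmatrix}0&S_m(A)\\0&0\end{pmatrix}.
\]
So Theorem \ref{t:model} applies.
\end{proof}

For compactly supported symbols, strong type estimates pass from Schur to Fourier multipliers without amenability \cite{PRS22,PST25}. Jensen's inequality gives the same for weak type estimates with $p<2$.

\begin{proof}[Proof of Theorem \ref{t:group}]
Let $m=\rho_+^\delta$. Fix a compact neighbourhood $U$ of $e$ in $G$, and put $V=U\cup(\supp m)U$. For $W\subset G$, let $|W|$ be the Haar measure in $H$ of $W\cap H$, and let $P_W$ be multiplication by $\chi_{W\cap H}$ on $L_2(H)$. Cover $V$ by finitely many sets $xU_0$, where $U_0$ is a neighbourhood of $e$ with $U_0^{-1}U_0\subset U$. If $xU_0$ contains a point $g\in H$, then $xU_0\subset gU$. Therefore
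\begin{equation}\label{e:doub}
|V|\lc|U|\quad\text{uniformly in }H .
\end{equation}

A bounded element $f\in L_2(\LL_\sigma H)$ has kernel $\sigma(xy^{-1},y)\widehat f(xy^{-1})$. So for compact $W$,
\begin{equation}\label{e:planch}
\Tr(P_Wf^*fP_W)=|W|\,\tau(f^*f).
\end{equation}
Factoring $f$ in $L_2\cdot L_2$ gives $\|P_VfP_V\|_{\Sc_1}\le|V|\|f\|_1$. By interpolation with the trivial case $p=\infty$,
\begin{equation}\label{e:comp}
\|P_VfP_U\|_{\Sc_p}\le\|P_VfP_V\|_{\Sc_p}\le|V|^{1/p}\|f\|_p .
\end{equation}

Let $f$ be bounded and of finite rank, and put $b=T_mf$. This operator is bounded, because $m\widehat f\in L_1(H)$. Choose $a\in C_c^\infty(G\times G)$ equal to $1$ on $V\times U$, and let $\phi(x,y)=\rho(xy^{-1})$. Comparing kernels, we find $bP_U=S_{a\phi_+^\delta}(P_VfP_U)$. By Theorem \ref{t:schur} and \eqref{e:comp}, the singular values $s_n$ of $bP_U$ satisfy
\[
\#\{n:s_n>t\}\lc t^{-p}|V|\|f\|_p^p .
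\]
Let $(\zeta_n)$ be an orthonormal basis of $P_UL_2(H)$ consisting of eigenvectors of $P_Ub^*bP_U$. The function $\Phi(u)=\min(u,\lambda^2)$ is concave. So \eqref{e:planch} and Jensen's inequality give
\begin{align*}
|U|\lambda^2\tau(|b|>\lambda)&\le\sum_n\langle\Phi(b^*b)\zeta_n,\zeta_n\rangle\le\sum_n\Phi(s_n^2)\\
&=\int_0^\lambda2t\,\#\{n:s_n>t\}\,dt\lc\lambda^{2-p}|V|\|f\|_p^p .
\end{align*}
Now use \eqref{e:doub}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:nil}]
The uniform bound is Theorem \ref{t:group} for $H=D_{1/R}\Gamma$ with the transported cocycle. Convergence is clear when $\widehat f$ is finitely supported, and such $f$ are dense in $L_p$.
\end{proof}

\section{Proof of the estimate on the unit cube: Theorem \ref{t:model}}\label{s:cz}

By linearity, homogeneity and density, it suffices to show that
\begin{equation}\label{e:goal}
\tau(|S_mA|>1)\lc\tau(h),\qquad h=A^p,
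\end{equation}
when $A\ge0$ is bounded and of finite rank. We fix such an $A$ in this section and the next.

\subsection{The Calder\'on--Zygmund decomposition}
Fix a large integer $K$. We run Cuculescu's construction \cite{Cuc71} from fine blocks to coarse ones. Put $q_{K+1}=1$, and for $k=K,\dots,1$ put
\[
\pi_k=\chi_{(1,\infty)}\big(q_{k+1}\E_k(h)q_{k+1}\big),\qquad q_k=q_{k+1}-\pi_k .
\]
Finally let $\pi_0=q_1$ and $q_0=0$. Then $\pi_k,q_k\in\N_k$, the $\pi_k$ are mutually orthogonal, and $q_{k+1}=\pi_0+\dots+\pi_k$. We say that a projection has \emph{level} $j$ if it is one of $0,\pi_j,q_j,q_{j+1}$.

\begin{lemma}\label{l:cuc}
We have $\sum_{k=1}^K\tau(\pi_k)\le\tau(h)$. If $v$ has level $j$ and $0\le l\le j<K$, then
\begin{equation}\label{e:level}
\|\E_l(vhv)\|_\infty\le2^{d(j+1-l)} .
\end{equation}
\end{lemma}

\begin{proof}
For $k\ge1$ the construction gives $\tau(\pi_k)\le\tau(\pi_k\E_k(h))=\tau(\pi_kh)$, which proves the first assertion. It also gives $\E_k(q_khq_k)\le1$. A projection $v$ of level $j$ lies in $\N_j\subset\N_l$ and is dominated by $q_{j+1}$. Hence $\E_l(vhv)=v\E_l(q_{j+1}hq_{j+1})v$, and \eqref{e:reg} applies with $k=j+1$.
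\end{proof}

We decompose
\[
A=\sum_{k=0}^KB_k,\qquad B_k=q_{k+1}Aq_{k+1}-q_kAq_k=\pi_kAq_{k+1}+q_kA\pi_k .
\]
For $r\in\R$ define the shell
\[
\Sigma_{k,r}=\{(x,y)\in Q\times Q:|\phi(x,y)-r|\le2^{-k}\}.
\]
The following estimate is proved in Section \ref{s:shell}.

\begin{proposition}\label{p:shell}
There are numbers $\mu_k\ge0$ with $\sum_{k<K}\mu_k\lc\tau(h)$ such that
\[
\sup_{r\in\R}\nu_{B_k}(\Sigma_{k,r})\lc2^{2k\delta_p}\mu_k,\qquad0\le k<K .
\]
\end{proposition}

\subsection{The polynomial part}
We shall choose an integer $N$ and symbols $m_k$ as follows. We take $m_0=0$, and for $k\ge1$ the restriction of $m_k$ to each $I\times J$, $I,J\in\Q_k$, is a polynomial of degree less than $N$. With $\eps_k=m-m_k$,
\[
S_mA=\sum_{k=1}^KS_{m_k}B_k+\sum_{k=0}^KS_{\eps_k}B_k .
\]
Since $\pi_k$ commutes with $P_I$ for $I\in\Q_k$, there are $C_\gamma\in\N$ such that
\[
S_{m_k}(\pi_kAq_{k+1})=\sum_{I,J}\sum_{\gamma,\gamma'}c_{IJ}^{\gamma\gamma'}X^\gamma P_I\pi_kAq_{k+1}P_JX^{\gamma'}=\sum_{|\gamma|<N}X^\gamma\pi_kC_\gamma .
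\]
This operator has rank at most $N^d\tau(\pi_k)$. So does $S_{m_k}(q_kA\pi_k)$, by the same argument on the right. Thus \eqref{e:rank} and Lemma \ref{l:cuc} give
\[
\tau(|S_mA|>1)\lc\tau(h)+\Big\|\sum_{k<K}S_{\eps_k}B_k\Big\|_2^2+\sup|\eps_K|^2\,\|A\|_2^2 .
\]
Letting $K\to\infty$, we obtain \eqref{e:goal} once we know that
\begin{equation}\label{e:err}
\lim_{k\to\infty}\sup|\eps_k|=0\qquad\text{and}\qquad\Big\|\sum_{k<K}S_{\eps_k}B_k\Big\|_2^2\lc\tau(h).
\end{equation}

\subsection{The error for $m=a\phi_+^\delta$}
Take $N\ge\delta+2$ and $k\ge1$. If $|\phi|>2^{-k}$ throughout $I\times J$, let $m_k$ be there the Taylor polynomial of $m$ of degree $N-1$ at the centre. The values of $|\phi|$ on such a cube are comparable, so $|\eps_k|\lc2^{-kN}|\phi|^{\delta-N}$. On the other cubes let $m_k=0$; there $|\phi|\lc2^{-k}$ and $|\eps_k|\lc|\phi|^\delta$. Hence for all $k\ge0$,
\[
|\eps_k|\lc2^{-k\delta_p}\omega(2^k\phi),\qquad\omega(u)=\min(|u|^\delta,|u|^{-2}).
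\]
Since $\delta\ge\delta_p>0$, we have $\sup|\eps_k|\to0$ and $\sum_k\omega(2^ku)\lc1$. Apply \eqref{e:cs} with $f_k=\omega(2^k\phi)^{1/2}$ and $g_k=\eps_k/f_k$, where $g_k=0$ on $\{\phi=0\}$. By Proposition \ref{p:shell},
\[
\Big\|\sum_{k<K}S_{\eps_k}B_k\Big\|_2^2\lc\sum_{k<K}2^{-2k\delta_p}\sum_{n\in\Z}\frac{\nu_{B_k}(\Sigma_{k,n2^{-k}})}{1+n^2}\lc\sum_{k<K}\mu_k\lc\tau(h).
\]
This proves \eqref{e:err}.

\subsection{The error for $m=aF(\phi)$}
Let $\alpha=\delta_p+\frac12$ and choose $\frac12<\beta<\alpha<N$. Define $F_k$ by $\widehat F_k=\chi_{[-2^k,2^k]}\widehat F$. For $k\ge1$, let $m_k$ be on each $I\times J$ the Taylor polynomial of $aF_k(\phi)$ of degree $N-1$ at the centre. Then
\[
|\eps_k|\lc|F-F_k|(\phi)+2^{-kN}\sum_{i\le N}\ \sup_{|u-\phi|\le C2^{-k}}|F_k^{(i)}(u)| .
\]
The Sobolev embedding $W^{\beta,2}(\R)\subset\ell_2(L_\infty)$ gives, after scaling,
\[
\sum_{n\in\Z}\ \sup_{|u-n2^{-k}|\le C'2^{-k}}|g(u)|^2\lc2^k\int\langle2^{-k}t\rangle^{2\beta}|\widehat g(t)|^2\,dt .
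\]
Apply this to $F-F_k$ and to the functions $2^{-kN}F_k^{(i)}$. Since $1-2\alpha=-2\delta_p$, we get
\begin{equation}\label{e:gam}
\sum_{n\in\Z}\ \sup_{\Sigma_{k,n2^{-k}}}|\eps_k|^2\lc2^{-2k\delta_p}\gamma_k^2 ,
\end{equation}
where
\[
\gamma_k^2=\int\min\big\{(2^{-k}\langle t\rangle)^{2(N-\alpha)},(2^{-k}\langle t\rangle)^{2(\beta-\alpha)}\big\}\langle t\rangle^{2\alpha}|\widehat F(t)|^2\,dt .
\]
For $k=0$, \eqref{e:gam} holds with $\gamma_0=\|F\|_\infty$. We have $\sum_k\gamma_k^2\lc\|F\|_{W^{\alpha,2}}^2$, so $\sup|\eps_k|\to0$. Proposition \ref{p:shell} and \eqref{e:gam} give $\|S_{\eps_k}B_k\|_2\lc\gamma_k\mu_k^{1/2}$. Now \eqref{e:err} follows from the Cauchy--Schwarz inequality. This proves Theorem \ref{t:model}.

\section{Proof of the shell estimate: Proposition \ref{p:shell}}\label{s:shell}

We have $q_kA\pi_k=(\pi_kAq_k)^*$, and the hypotheses on $\phi$ are symmetric in $x$ and $y$. It therefore suffices to estimate $\nu_{\pi_kAq}(\Sigma_{k,r})$ for $q\in\{q_k,q_{k+1}\}$.

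\subsection{The case $p=1$}
Here $h=A$. By transversality, $\{y\in Q:|\phi(x,y)-r|\le t\}$ has measure $O(t)$, uniformly in $x$ and $r$. So for each $I\in\Q_k$, at most $C2^{k(d-1)}$ cubes $J\in\Q_k$ are such that $I\times J$ meets $\Sigma_{k,r}$. By \eqref{e:level} with $l=j=k$,
\[
\|P_I\pi_kAqP_J\|_2^2\le\|P_I\pi_kA^{1/2}\|_2^2\,\|P_JqAqP_J\|_\infty\le2^d\|P_I\pi_kA^{1/2}\|_2^2 .
\]
Summing over these pairs gives $\nu_{\pi_kAq}(\Sigma_{k,r})\lc2^{k(d-1)}\tau(\pi_kh)$. Since $2\delta_1=d-1$, we may take $\mu_k=\tau(\pi_kh)$.

\subsection{Estimates of the oscillating pieces}
From now on $p>1$, so $\phi$ is curved. By a \emph{wave of level} $l\ge0$ we mean a symbol
\[
\Psi=\psi\big(2^l(\phi-r)\big),\qquad r\in\R,
\]
where $\widehat\psi$ lies in a fixed bounded subset of $C_c^\infty([-2,2])$, and $\widehat\psi$ vanishes on $[-\frac12,\frac12]$ if $l\ge1$. We choose the bounded set so that $\overline\Psi$ is again a wave, and so that it contains the functions constructed next.

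Fix $w\ge\chi_{[-1,1]}$ with $\widehat w\in C_c^\infty(-1,1)$. Fix also $\beta_0\in C_c^\infty(-2,2)$ equal to $1$ on $[-1,1]$, and put $\beta_l(t)=\beta_0(t)-\beta_0(2t)$ for $l\ge1$. If $\widehat\psi_l(t)=\widehat w(2^{l-k}t)\beta_l(t)$, then
\[
w(2^ku)=\sum_{l=0}^k2^{l-k}\psi_l(2^lu).
\]
Thus for all $k$ and $r$ there are waves $\Psi_l$ of level $l$ such that
\begin{equation}\label{e:tomas}
\nu_B(\Sigma_{k,r})\le\sum_{l=0}^k2^{l-k}|\langle S_{\Psi_l}B,B\rangle|\qquad\text{for all }B\in L_2(\N).
\end{equation}

The next lemma is classical (see \cite[Chapter XI]{Ste93}). We include the proof to make the uniformity in $r$ clear.

\begin{lemma}\label{l:osc}
Let $\eta\in C_c^\infty(\R^{2d})$ be supported where $\phi$ is defined and curved, and let $\Psi$ be a wave of level $l$. The operator on $L_2(\R^d)$ with kernel $\eta\Psi$ has norm $O(2^{-l(d+1)/2})$.
\end{lemma}

\begin{proof}
We may assume $l\ge1$. Since $\psi$ decays rapidly, we may also insert a factor $\chi_1(\phi-r)$, where $\chi_1$ is smooth, equals $1$ near $0$ and has small support. Choose $\chi_2\in C_c^\infty(1,2)$ with integral $1$. In the variables $(x_0,x),(y_0,y)\in\R^{d+1}$, consider the kernel
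\[
e^{i2^lx_0y_0(\phi(x,y)-r)}\,\eta(x,y)\,\chi_1(\phi(x,y)-r)\,x_0\,\chi_2(x_0)\,\widehat\psi(x_0y_0).
\]
The mixed Hessian of the phase $x_0y_0(\phi-r)$ has determinant
\[
(x_0y_0)^d\det\begin{pmatrix}\phi-r&\nabla_y\phi\\ \nabla_x\phi&\partial^2_{xy}\phi\end{pmatrix}.
\]
By \eqref{e:curv}, this stays away from $0$ on the support of the amplitude. H\"ormander's theorem \cite{Hor73} states that a kernel $e^{i\Lambda\Phi}b$ on $\R^n\times\R^n$, with $b\in C_c^\infty$ and nondegenerate mixed Hessian of the real phase $\Phi$ on $\supp b$, has $L_2$ operator norm $O(\Lambda^{-n/2})$. Our phases and amplitudes form bounded families, so we get $O(2^{-l(d+1)/2})$ uniformly. The integral of the kernel in $x_0$ and $y_0$ is $2\pi\eta\chi_1(\phi-r)\Psi$. The lemma follows by testing on functions which are constant in $x_0$, respectively $y_0$, on $[-2,2]$.
\end{proof}

\begin{lemma}\label{l:corner}
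Let $\Psi$ be a wave of level $l$, and let $b_1,b_2\in\N$ have finite rank. Then
\[
\|S_\Psi(b_1b_2)\|_\infty\lc2^{l(d-1)/2}\,\|\E_l(b_1b_1^*)\|_\infty^{1/2}\,\|\E_l(b_2^*b_2)\|_\infty^{1/2}.
\]
\end{lemma}

\begin{proof}
Fix $\eta$ as in Lemma \ref{l:osc}, equal to $1$ on $\overline Q\times\overline Q$, and put
\[
W=(1-4^{-l}\Delta_x)^d(1-4^{-l}\Delta_y)^d(\eta\Psi).
\]
This is a finite sum of terms $c\,\widetilde\eta\,\psi^{(i)}(2^l(\phi-r))$, with $|c|\le1$ and $\widetilde\eta$ independent of $l$ and $r$. By Lemma \ref{l:osc}, the operator with kernel $W$ has norm $O(2^{-l(d+1)/2})$. It has the same norm on Hilbert space valued functions.

Let $\kappa$ be the convolution kernel of $(1-4^{-l}\Delta)^{-d}$ on $\R^d$. It is continuous, and $0\le\kappa(x)\lc2^{ld}(1+2^l|x|)^{-d-1}$. Since $\eta\Psi=W*(\kappa\otimes\kappa)$,
\[
S_\Psi(b_1b_2)=\iint W(x,y)\,\kappa(X-x)\,b_1b_2\,\kappa(X-y)\,dx\,dy ,
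\]
with convergence in both $\N$ and $L_2(\N)$. Let $\xi,\zeta$ be unit vectors in a Hilbert space on which $\N$ acts. Then
\[
|\langle S_\Psi(b_1b_2)\xi,\zeta\rangle|^2\lc2^{-l(d+1)}\int\|b_1^*\kappa(X-x)\zeta\|^2dx\int\|b_2\kappa(X-y)\xi\|^2dy .
\]
For $J\in\Q_l$ let $\kappa_J(y)=\sup_{y'\in J}\kappa(y'-y)$. Then $\sum_J\kappa_J\lc2^{ld}$ and $\int\kappa_J\lc1$. Moreover $\|b_2P_J\|_\infty^2\le\Lambda:=\|\E_l(b_2^*b_2)\|_\infty$. Hence
\[
\|b_2\kappa(X-y)\xi\|^2\le\Lambda\Big(\sum_J\kappa_J(y)\|P_J\xi\|\Big)^2\lc2^{ld}\Lambda\sum_J\kappa_J(y)\|P_J\xi\|^2 ,
\]
and the integral in $y$ is $O(2^{ld}\Lambda)$. The integral in $x$ is estimated in the same way.
\end{proof}

\subsection{Interaction of two spectral bands}
Put $\theta=\frac2p-1$. Then
\[
\frac2{d+1}\le\theta<1,\qquad1-\frac1p=\frac{1-\theta}2,\qquad2\delta_p=d\theta-1 .
\]
For $s\in\Z$ let $A_s=A\chi_{[2^s,2^{s+1})}(h)$ and $h_s=A_s^p$. Then $A=\sum_sA_s$, $h=\sum_sh_s$, and
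\begin{equation}\label{e:band}
A_s\le2^{-(1-\theta)s/2}h_s,\qquad A_s^2\le2^{\theta(s+1)}h_s .
\end{equation}
For $l\le k$ put
\[
s_{k,l}=dk-l/\theta .
\]
The next lemma shows that a wave of level $l$ essentially sees only the bands with $s$ near $s_{k,l}$.

\begin{lemma}\label{l:bil}
There is $c>0$ with the following property. Let $0\le l\le j,j'\le k<K$ and $s,s'\in\Z$. Let $v$ and $v'$ be projections of levels $j$ and $j'$, and put
\[
B=\pi_kA_sv,\quad B'=\pi_kA_{s'}v',\quad\mu=\tau((\pi_k+v)h_s),\quad\mu'=\tau((\pi_k+v')h_{s'}).
\]
Then for every wave $\Psi$ of level $l$,
\[
|\langle S_\Psi B,B'\rangle|\lc2^{\theta s_{k,l}}\,2^{-c(|s-s_{k,l}|+k-j)}\,2^{-c(|s'-s_{k,l}|+k-j')}\,(\mu+\mu').
\]
\end{lemma}

\begin{proof}
Write $z=s-s_{k,l}$ and $z'=s'-s_{k,l}$. By \eqref{e:band} and the Cauchy--Schwarz inequality,
\begin{equation}\label{e:12}
\|B\|_2^2\lc2^{\theta s}\mu,\qquad\|B\|_1\le\tau(\pi_kA_s)^{1/2}\tau(vA_s)^{1/2}\le2^{-(1-\theta)s/2}\mu .
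\end{equation}
Apply Lemma \ref{l:corner} with $b_1=\pi_kA_s^{1/2}$ and $b_2=A_s^{1/2}v$. By \eqref{e:band}, the inequality $h_s\le h$ and \eqref{e:level},
\begin{align*}
\|S_\Psi B\|_\infty&\lc2^{-(1-\theta)s/2}\,2^{l(d-1)/2}\,2^{d(k-l)/2}\,2^{d(j-l)/2}\\
&=2^{-(1-\theta)s/2}\,2^{dk-l(d+1)/2}\,2^{-d(k-j)/2}.
\end{align*}
The assumption $p\le p_d$ gives $dk-l(d+1)/2\le s_{k,l}$. Pairing with $B'\in L_1(\N)$, we obtain
\begin{equation}\label{e:1inf}
|\langle S_\Psi B,B'\rangle|\lc2^{\theta s_{k,l}}\,2^{-(1-\theta)(z+z')/2}\,2^{-d(k-j)/2}\,\mu' .
\end{equation}

Consider first the case $B'=B$. For a wave $\Psi_i$ of any level $i\le l$, estimate \eqref{e:1inf} at level $i$ and the $L_2$ bound in \eqref{e:12} give
\[
|\langle S_{\Psi_i}B,B\rangle|\lc2^{\theta s_{k,i}}\min\big\{2^{\theta(s-s_{k,i})},\,2^{-(1-\theta)(s-s_{k,i})}\big\}\,\mu .
\]
We have $2^{i-l}2^{\theta s_{k,i}}=2^{\theta s_{k,l}}$. The minima have a bounded sum over $i$, because the $s_{k,i}$ form an arithmetic progression of step $1/\theta$. So \eqref{e:tomas}, with $l$ in place of $k$, shows that $\nu_B(\Sigma_{l,r})\lc2^{\theta s_{k,l}}\mu$ for every $r$. Summing over $r\in2^{-l}\Z$ with the rapid decay of $\psi$, we get
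\[
\|S_\Psi B\|_2^2\lc2^{\theta s_{k,l}}\mu .
\]

Return to general $B'$. The last estimate and \eqref{e:12} give
\begin{equation}\label{e:22}
|\langle S_\Psi B,B'\rangle|\lc2^{\theta s_{k,l}}\,2^{\theta z'/2}\,(\mu+\mu').
\end{equation}
Since $S_\Psi^*=S_{\overline\Psi}$, we may interchange $B$ and $B'$ in \eqref{e:1inf} and \eqref{e:22}. With $n=k-\min(j,j')$, this yields
\[
|\langle S_\Psi B,B'\rangle|\lc2^{\theta s_{k,l}}\,2^{g(z,z',n)/2}\,(\mu+\mu'),
\]
where
\[
g(z,z',n)=\min\{\theta z,\ \theta z',\ -(1-\theta)(z+z')-dn\}.
\]
The function $g$ is continuous and positively homogeneous of degree one. It is negative on $\R^2\times[0,\infty)$ except at the origin. Therefore $g\le-c'(|z|+|z'|+n)$ for some $c'>0$. Since $2n\ge(k-j)+(k-j')$, the lemma follows.
\end{proof}

\subsection{The case $1<p\le p_d$}
Apply \eqref{e:tomas} to $\pi_kAq$. In the term with index $l$, decompose
\[
\pi_kAq=\sum_{j=l}^k\sum_{s\in\Z}\pi_kA_sv_j,\qquad v_l=qq_{l+1},\quad v_j=q\pi_j\ \ (l<j\le k).
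\]
The series converges in $L_2(\N)$, and $v_j$ has level $j$. Note that $2^{l-k}2^{\theta s_{k,l}}=2^{2k\delta_p}$. We expand the inner product and apply Lemma \ref{l:bil}. By symmetry it is enough to keep the terms containing $\mu$, and in these the sum over $j'$ and $s'$ is bounded. Using $v_j\le\pi_j$ for $j>l$ and $v_l\le1$, we find
\[
\nu_{\pi_kAq}(\Sigma_{k,r})\lc2^{2k\delta_p}\mu_k,\qquad\mu_k=\mu_k^{(1)}+\mu_k^{(2)},
\]
where
\begin{align*}
\mu_k^{(1)}&=\sum_{0\le l\le j\le k}\ \sum_{s\in\Z}2^{-c(k-j)}\,2^{-c|s-s_{k,l}|}\,\tau((\pi_k+\pi_j)h_s),\\
\mu_k^{(2)}&=\sum_{0\le l\le k}\ \sum_{s\in\Z}2^{-c(k-l)}\,2^{-c|s-s_{k,l}|}\,\tau(h_s).
\end{align*}
These numbers do not depend on $r$.

In $\mu_k^{(1)}$ we sum first over $l$ and then over $s$. This gives
\[
\sum_{k<K}\mu_k^{(1)}\lc\sum_{0\le j\le k<K}2^{-c(k-j)}\tau((\pi_k+\pi_j)h)\lc\tau(h).
\]
In $\mu_k^{(2)}$ we put $n=k-l$. Then $s_{k,l}=dn+(d-\frac1\theta)l$, and $d-\frac1\theta\ge\frac{d-1}2>0$. So for fixed $n$ and $s$ the sum over $l$ is bounded, and
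\[
\sum_{k<K}\mu_k^{(2)}\lc\sum_{n\ge0}2^{-cn}\sum_{s\in\Z}\tau(h_s)\lc\tau(h).
\]
This completes the proof of Proposition \ref{p:shell}.

\section{Proof of the sharpness of the index: Theorem \ref{t:sharp}}\label{s:sharp}

By duality we may assume $1<p\le p_d$. If $\delta>\delta_p$, choose $1<p_1<p$ with $\delta\ge\delta_{p_1}$. Statements (i)--(iii) then follow by interpolating the weak type $(p_1,p_1)$ estimates with the $L_2$ bound.

Now let $0<\delta\le\delta_p$. As in \cite{LS11,dLS18} for spheres, the obstruction comes from the singular values of the symbol, viewed as a kernel.

\begin{lemma}\label{l:weyl}
Suppose that $\phi$ vanishes and is curved at $(x^0,y^0)$, and that $a(x^0,y^0)\ne0$. Let $\chi_1,\chi_2$ be smooth cutoffs with sufficiently small supports, equal to $1$ near $x^0$ and $y^0$. Then the operator $T$ with kernel $\chi_1(x)\chi_2(y)a\phi_+^\delta$ does not belong to $\Sc_p$.
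\end{lemma}

\begin{proof}
The Fourier transform of $u_+^\delta$ equals $c_\pm|t|^{-\delta-1}$ for $\pm t>0$, with $c_\pm\ne0$. So $T$ is a classical Fourier integral operator of order $-\gamma$, where $\gamma=\delta+\frac{d+1}2$. By \eqref{e:curv}, its canonical relation is a canonical graph when the supports are small. By the composition theorem \cite[Chapter 25]{Hor85}, $T^*T$ is a compactly supported classical pseudodifferential operator of order $-2\gamma$, whose principal symbol is not identically zero. By the Weyl law of \cite{BS77}, the eigenvalues of such a positive operator are asymptotic to $Cn^{-2\gamma/d}$ with $C>0$. Finally, $\delta\le\delta_p$ means $p\gamma\le d$.
\end{proof}

The operator $T$ is the image under $S_{a\phi_+^\delta}$ of the rank one operator with kernel $\chi_1(x)\chi_2(y)$. So (i) fails.

For (ii) and (iii) we use the notation of the proof of Theorem \ref{t:group}, with $\sigma=1$. Let
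\[
f=\frac1{|U|}\Big(\int_{V\cap H}u_g\,dg\Big)\Big(\int_{U\cap H}u_g\,dg\Big)^* .
\]
Then $\widehat f=1$ on $H\cap\supp m$. Also $\|f\|_\infty\le|V|$, and $\|f\|_1\lc1$ by \eqref{e:doub}. Hence $\|f\|_p\lc|V|^{1-1/p}$. By \eqref{e:comp}, the operator $T^H=P_V(T_mf)P_U$, whose kernel is $m(xy^{-1})$ on $(V\cap H)\times(U\cap H)$, satisfies
\begin{equation}\label{e:TH}
\|T^H\|_{\Sc_p}\lc|V|\,\|T_m\|_{L_p(\LL H)\to L_p(\LL H)} .
\end{equation}
Choose $g$ with $\rho(g)=0$. Then $(g,e)$ is an interior point of $V\times U$. Let $T$ be the operator of Lemma \ref{l:weyl} at this point, with $a=1$. If (ii) held, \eqref{e:TH} with $H=G$ would give $T=\chi_1T^G\chi_2\in\Sc_p$, which is false.

Finally suppose that (iii) holds, and take $H=D_{1/R}\Gamma$ with counting measure. A lattice in a nilpotent group is cocompact, so $G$ is the disjoint union of the sets $\gamma\Omega$, $\gamma\in\Gamma$, for some relatively compact Borel set $\Omega$. Let $\Omega_R=D_{1/R}\Omega$, and let $v_R$ be its Haar measure in $G$. The sets $\gamma\Omega_R$, $\gamma\in V\cap H$, are disjoint and lie in a fixed compact set. Hence $v_R|V|\lc1$.

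Consider the operator on $L_2(G)$ whose kernel equals $m(\gamma\gamma'^{-1})$ on $\gamma\Omega_R\times\gamma'\Omega_R$, for $\gamma\in V\cap H$ and $\gamma'\in U\cap H$, and vanishes elsewhere. Its $\Sc_p$ norm is $v_R\|T^H\|_{\Sc_p}$, which is bounded in $R$ by \eqref{e:TH}. After multiplication by $\chi_1(x)\chi_2(y)$, these kernels converge uniformly to the kernel of $T$ as $R\to\infty$. The $\Sc_p$ norm is lower semicontinuous, so $T\in\Sc_p$. This contradicts Lemma \ref{l:weyl}, and Theorem \ref{t:sharp} is proved.

\end{document}
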